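\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb,stmaryrd}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\Bbf}{\mathbf{B}}
\newcommand{\Cbf}{\mathbf{C}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\nV}{\mathsf{V}}
\newcommand{\nE}{\mathsf{E}}
\newcommand{\Sing}{\mathrm{Sing}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diverg}{div}

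\title[Non-flat singularities of mod$(q)$ area-minimizing currents]{Structure of mod$(q)$ area-minimizing hypersurfaces near non-flat singularities: the case $q=5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every two-dimensional mod$(5)$ area-minimizing cone in $\R^3$ is a plane or an open book. Hence the interior singular set of a mod$(5)$ area-minimizing surface in a three-manifold consists of disjoint regular curves, along which the sheets meet classically. This extends the theorems of Taylor mod$(3)$ and White mod$(4)$, and solves a problem recorded by Morgan. For $m$-dimensional hypersurfaces, the same structure holds outside a countably $(m-3)$-rectifiable set. For an arbitrary modulus, we show that a minimizing cone in $\R^3$ other than a plane or an open book would need at least fourteen singular rays.
\end{abstract}

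\maketitle

\section{Introduction}

This paper concerns the interior singularities of hypersurfaces which minimize area mod$(q)$, for an integer $q\geq 2$. These solve the Plateau problem for flat chains with coefficients in $\Z_q$; see \cite{DLHMS} for the definitions. Unlike area-minimizing integral currents, they can have singularities of codimension one, where several sheets of total multiplicity $q$ end on a common boundary. For a surface in a three-manifold such singularities form curves. We ask whether these curves can run into one another at a non-flat point, as the singular curves of a soap film do at a tetrahedral point.

The answer is known to be negative for three moduli. Minimizing surfaces mod$(2)$ in three-manifolds are smooth in the interior; see Federer \cite{Federer}. Taylor \cite{Taylor} proved that minimizing surfaces mod$(3)$ in $\R^3$ have only triple junctions. White \cite{White79} showed that a minimizing hypersurface mod$(4)$ locally splits into two minimizers mod$(2)$. For general $q$, the theory developed in \cite{White86,DLHMS,DLHMSS,DLHMSS-fine,MW,SSS} describes a two-dimensional minimizer of codimension one near two kinds of singular points:
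\begin{itemize}
\item[(1)] if a tangent cone is an \emph{open book}, that is, a union of at least three half-planes with a common boundary line, then the point is a \emph{classical singularity} \cite{DLHMSS,MW};
\item[(2)] if a tangent cone is a plane, then $q$ is even \cite{White86}, and Skorobogatova, Spolaor and Stuvard \cite{SSS} show that the surface is modelled on a special multiple-valued function built from a homogeneous harmonic polynomial.
\end{itemize}
This leaves the points whose tangent cones are neither planes nor open books. We call a non-zero two-dimensional mod$(q)$ area-minimizing cone in $\R^3$, without boundary mod$(q)$, a \emph{vertex cone} if it is of neither type. Whether vertex cones exist has been open for every $q\geq 5$. Morgan \cite{Morgan} records the classification of singularities mod$(5)$ in three dimensions as an open problem, and Minter and Stanbury \cite[Question 5]{MS} pose the question for general $q$.

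When $q=3$ all junction angles are equal, so the link of a cone belongs to a short list of equiangular geodesic nets. When $q\geq5$, sheets of different multiplicities meet at angles which can vary continuously, and no such list is available. Here we settle the case $q=5$. We work in the following setting.

\begin{assumption}\label{a:main}
Let $m\geq2$, and let $\Sigma$ be a smooth $(m+1)$-dimensional Riemannian manifold. The $m$-dimensional current $T$ is area-minimizing mod$(q)$ in an open set $U\subset\Sigma$, and $\partial T=0$ mod$(q)$ in $U$. We write $\Sing(T)$ for its singular set in $U$. A point of $\Sing(T)$ is \emph{classical} if, in a neighborhood of it, $\Sing(T)$ is a $C^{1,\alpha}$ submanifold of dimension $m-1$ and $T$ is a sum of $C^{1,\alpha}$ hypersurfaces-with-boundary, of total multiplicity $q$, which meet transversally along that submanifold.
\end{assumption}

Our first main result is the following.

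\begin{theorem}\label{t:main}
There are no vertex cones mod$(5)$. Consequently, if $T$ is as in Assumption \ref{a:main} with $q=5$, then the set $\Scal$ of non-classical points of $\Sing(T)$ is empty when $m=2$, and is relatively closed and countably $(m-3)$-rectifiable when $m\geq3$.
\end{theorem}

The previous bound on the dimension of $\Scal$ was $m-2$; see \cite{DLHMSS}. In a closed three-manifold, Theorem \ref{t:main} says that a minimizer in any class of $H_2(\Sigma;\Z_5)$ is singular along at most finitely many disjoint closed curves. We also obtain a Bernstein theorem.

\begin{corollary}\label{c:bernstein}
A two-dimensional current without boundary mod$(5)$ which is area-minimizing mod$(5)$ in all of $\R^3$ is an open book or a finite sum of parallel planes.
\end{corollary}

Our second main result, which is a step in the proof of the first, holds for every modulus.

\begin{theorem}\label{t:fourteen}
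For every $q$, a vertex cone mod$(q)$ has an even number of singular rays, and this number is at least $14$.
\end{theorem}

\begin{remark}
We do not decide whether vertex cones exist for $q\geq6$. Sections \ref{s:polytope} and \ref{s:displace} and Proposition \ref{p:lower} apply to all moduli. Our treatment of cones with many rays also uses a lower bound for the area of a convex $q$-gon with unit sides. There is no such bound for even $q$, and for odd $q\geq7$ it is too weak for our argument.
\end{remark}

\section{Strategy of proof and structure of article}

Section \ref{s:prelim} collects the results which we quote. In Section \ref{s:polytope} we identify a vertex cone with the normal fan of a convex polytope $P$, whose edge lengths are the multiplicities of the cone. This is the classical reciprocal figure of Maxwell. The mod$(q)$ structure forces every face of $P$ to have perimeter $q$ and every vertex to have even degree.

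In Section \ref{s:displace} we deduce from Euler's formula that the sheets of the cone can be moved parallel to themselves in at least two ways other than by translation, without breaking the junctions far from the origin. A logarithmic cutoff makes such a displacement asymptotically free. Its cost near the origin is computed exactly by the flux identity behind the paired calibrations of Lawlor and Morgan \cite{LM} and Brakke \cite{Brakke}. This proves Theorem \ref{t:fourteen}.

In Section \ref{s:density} we take $q=5$ and estimate the density of a cone with at least $14$ rays from both sides. The upper bound comes from a competitor built by the method of interior parallels (cf.\ \cite{Polya}). The lower bound is a refinement, for polytopes, of Minkowski's inequality between mean width and surface area. The two bounds are incompatible.

\section{Notation and preliminaries}\label{s:prelim}

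We write $\Bbf_r$ for the open ball of radius $r$ about the origin of $\R^3$, and $\Sph=\partial\Bbf_1$. For $a\in\Z_q$, we let $|a|_q$ be the least absolute value of an integer representing $a$. Currents are identified with their classes mod$(q)$, and $\|T\|$ is the mass measure mod$(q)$. If the sets $\Omega_i$ form a finite partition of $\R^3$ with piecewise Lipschitz interfaces and $u_i\in\Z_q$, then $\partial\sum_i u_i\llbracket\Omega_i\rrbracket$ has multiplicity $|u_i-u_j|_q$ between $\Omega_i$ and $\Omega_j$.

We use the following known facts. In (F2) and (F3), $T$ is as in Assumption \ref{a:main}.
\begin{itemize}
\item[(F1)] The link of a two-dimensional stationary integral cone is a finite union of geodesic arcs with constant multiplicities \cite{AA}.
\item[(F2)] Tangent cones to $T$ are area-minimizing mod$(q)$, and if $\Cbf\times\R^j$ is area-minimizing mod$(q)$ then so is $\Cbf$ \cite{DLHMS}. A non-flat minimizing hypercone which is invariant along an $(m-1)$-dimensional subspace has the form $\sum_i w_i\llbracket H_i\rrbracket$. Here the $H_i$ are distinct half-hyperplanes which induce the same orientation on their common boundary, $0<w_i<q/2$, and $\sum_iw_i=q$ \cite[Proposition 3.5]{DLHMSS}. These are the open books.
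\item[(F3)] If a tangent cone to $T$ at $x$ is a hyperplane of multiplicity less than $q/2$, then $x$ is a regular point \cite{White86}. If a tangent cone at $x$ is an open book, then $x$ is a classical singularity \cite{DLHMSS,MW}.
\item[(F4)] Up to isomorphism, there is exactly one $3$-connected $4$-regular simple planar graph with $8$ vertices, and there are exactly three with $10$ vertices \cite{BDG}. They are the basic polyhedra $8^*$, $10^*$, $10^{**}$, $10^{***}$ of \cite{Conway}.
\end{itemize}

Let $P\subset\R^3$ be a three-dimensional convex polytope with vertices $p_i$. We often refer to a vertex by its index. A \emph{face} always means a two-dimensional face. The support function and the normal cones of $P$ are
\[
h(x)=\max_i\,p_i\cdot x\,,\qquad \Omega_i=\{x: h(x)=p_i\cdot x\}\,.
\]
The \emph{cells} $\Omega_i\cap\Sph$ are convex spherical polygons. An edge $e=ij$ of $P$, of length $w_e=|p_i-p_j|$, corresponds to the arc $e^*=\Omega_i\cap\Omega_j\cap\Sph$, whose length we denote by $\ell_e\in(0,\pi)$. This arc joins the outer unit normals $n_f$, $n_g$ of the two faces containing $e$. The angle of the $i$-th cell at $n_f$ equals the exterior angle of $f$ at $p_i$.

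\section{The polytope of a 2-dimensional cone}\label{s:polytope}

\begin{proposition}\label{p:polytope}
Let $\Cbf$ be a vertex cone mod$(q)$. There are a three-dimensional convex polytope $P$ and labels $u_i\in\Z_q$ on its vertices such that:
\begin{itemize}
\item[(a)] $\Cbf=\partial\sum_iu_i\llbracket\Omega_i\rrbracket$, and the singular rays of $\Cbf$ are spanned by the face normals $n_f$;
\item[(b)] $|p_i-p_j|=|u_i-u_j|_q<q/2$ for every edge $ij$;
\item[(c)] every face has perimeter $q$;
\item[(d)] if each edge is directed from $i$ to $j$ when $u_j-u_i\equiv|p_i-p_j|$, then the boundary of every face is a directed cycle.
\end{itemize}
\end{proposition}

\begin{proof}
By (F1) and the constancy theorem, $\Cbf$ is a finite sum of oriented planar sectors with constant multiplicities, meeting along rays. We assign a vector $p\in\R^3$ and a label $u\in\Z_q$ to each component of the complement of its support. Start with arbitrary values in one component. On crossing a sector of multiplicity $w$ in the direction of its unit normal $\nu$, add $w\nu$ to $p$, and add $\pm w$ to $u$ according to the orientation of the sector. Along a small loop around a ray, the total change of $p$ vanishes by stationarity, and that of $u$ vanishes since $\partial\Cbf=0$ mod$(q)$. Hence $p$ and $u$ are well defined.

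The function $h(x)=p(x)\cdot x$ extends continuously to $\R^3$. It is convex along a generic line, because its slope increases at each crossing. It is therefore convex, and it is the support function of a polytope $P$. The support of $\Cbf$ is the set where $h$ is not differentiable, and the multiplicities are the edge lengths of $P$. If $P$ were a segment or a polygon, $\Cbf$ would be a plane or an open book. Thus $P$ is three-dimensional and (a) holds. The remaining claims follow from (F2), applied to the tangent cone to $\Cbf$ at each $n_f$.
\end{proof}

We call a labelled polytope obtained in this way \emph{minimizing}. By (d), the boundaries of adjacent faces run in opposite senses when seen from outside. So the faces fall into two classes, and each edge lies on one face of each class. By (c), the classes have the same cardinality $k$, and $\Cbf$ has $2k$ singular rays.

Incoming and outgoing edges alternate around each vertex. All degrees are therefore even, and at least $4$. If $P$ has $\nV$ vertices and $\nE$ edges, then $2\nV\le\nE\le 3\nV-6$, and Euler's formula gives
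\begin{equation}\label{e:euler}
\nE=\nV+2k-2\,,\qquad 6\le\nV\leq 2k-2\,,\qquad \nE\leq4k-4\,.
\end{equation}

\begin{definition}
A pair of vertices $i,j$ is \emph{good} if $|u_i-u_j|_q\leq|p_i-p_j|$, and \emph{bad} otherwise.
\end{definition}

Edges are good by (b). The triangle inequality gives further good pairs.

\begin{lemma}\label{l:good}
In a minimizing polytope, the pair $i,j$ is good in each of the following cases:
\begin{itemize}
\item[(i)] $i$ and $j$ are opposite neighbors of a vertex of degree $4$;
\item[(ii)] $i$ lies on a face $f$, and $j$ is the third vertex of a triangular face which shares an edge with $f$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Call the common neighbor $v$. The edges $vi$ and $vj$ are both incoming or both outgoing, so $u_i-u_j\equiv\pm(|p_i-p_v|-|p_j-p_v|)$.

(ii) Let $a\to b$ be the common edge, so that $b\to j\to a$. Let $\sigma$ and $\sigma'$ be the lengths of the directed paths along $\partial f$ from $b$ to $i$ and from $i$ to $a$. The two faces have the same perimeter, so $u_i-u_j$ is represented by the integer
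\[
\sigma-|p_j-p_b|=|p_a-p_j|-\sigma'\,.
\]
Since $\sigma\geq|p_i-p_b|$, the left side is at least $-|p_i-p_j|$. Since $\sigma'\geq|p_a-p_i|$, the right side is at most $|p_i-p_j|$.
\end{proof}

\section{Parallel displacements and cones with few rays}\label{s:displace}

Throughout this section, $P$ is a minimizing polytope and $\Cbf$ is its cone.

\subsection{Parallel displacements}
Let $\Lcal$ be the space of real functions $c=(c_i)$ on the vertices of $P$ whose restriction to each face is affine. It contains the four-dimensional space of affine functions. A face with $d$ sides imposes $d-3$ linear conditions, so \eqref{e:euler} gives
\begin{equation}\label{e:dim}
\dim\Lcal\geq \nV-(2\nE-6k)=2k-\nV+4\geq6\,.
\end{equation}
For $c\in\Lcal$ and $x\in\R^3$, let $I_c(x)$ be the set of indices which maximize $p_i\cdot x+c_i$. Define
\[
\Omega_i^c=\{x:i\in I_c(x)\}\,,\qquad T_c=\partial\sum_iu_i\llbracket\Omega^c_i\rrbracket\,.
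\]
We say that $ij$ is a \emph{wall} of $c$ if $I_c(x)=\{i,j\}$ for some $x$. Since no three vertices of $P$ are collinear, this is equivalent to $\Hcal^2(\Omega_i^c\cap\Omega_j^c)>0$. A diagonal of a face is never a wall, because $c$ is affine on that face.

\begin{proposition}\label{p:displace}
Suppose that all walls of $c\in\Lcal$ are good pairs. Then $T_c$ is area-minimizing mod$(q)$ in $\R^3$. Moreover, if $x_0$ is a vertex of one of the polyhedra $\Omega_i^c$, then $P'=\conv\{p_j:j\in I_c(x_0)\}$ is a minimizing polytope.
\end{proposition}

Note that each $\Omega_i^c$ has a vertex, since it is non-empty and its recession cone $\Omega_i$ contains no line. If $c$ is not affine, then $P'$ has fewer vertices than $P$.

\begin{proof}
By compactness, there is $R_0$ such that $I_{tc}(x)$ is contained in a face of $P$ whenever $|x|\geq R_0$ and $t\in[0,1]$. Fix $\rho\geq R_0$. For large $R>\rho$, let $\eta$ equal $1$ on $\Bbf_R$, $0$ outside $\Bbf_{R^2}$, and $2-\log|x|/\log R$ in between. Set
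\[
G_i=\{x:i\in I_{\eta(x)c}(x)\}\,,\qquad S=\partial\sum_iu_i\llbracket G_i\rrbracket\,,\qquad \Xi=\sum_ip_i\mathbf 1_{G_i}\,.
\]
Thus $S=T_c$ in $\Bbf_R$ and $S=\Cbf$ outside $\overline\Bbf_{R^2}$.

We claim that, outside $\Bbf_\rho$, the interface $G_i\cap G_j$ has positive area only if $ij$ is an edge. Indeed, suppose that $x\in G_i\cap G_j\setminus\Bbf_\rho$ and that $ij$ is not an edge. Then $ij$ is a diagonal of a face $f$. On $f$ we can write $c_l=p_l\cdot X_f+\mathrm{const}$. A linear function on $f$ which is maximal at both ends of a diagonal is constant, so $x+\eta(x)X_f\in\R n_f$. For large $R$ the map $x\mapsto x+\eta(x)X_f$ is bi-Lipschitz. Hence $x$ lies on one of finitely many Lipschitz curves, which proves the claim.

Each interface $G_i\cap G_j$ lies in the set $\{(p_i-p_j)\cdot x+\eta(x)(c_i-c_j)=0\}$, which is a Lipschitz graph with small constant. Its unit normal $\nu_{ij}$ pointing into $G_i$ equals $(p_i-p_j)/|p_i-p_j|$ off the annulus $\{R\le|x|\le R^2\}$. On the annulus, the two vectors differ by at most $C(|x|\log R)^{-1}$, and so
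\begin{equation}\label{e:tilt}
|p_i-p_j|\leq(p_i-p_j)\cdot\nu_{ij}+\frac{C}{|x|^2\log^2R}\,.
\end{equation}
Here $C$ depends only on $P$ and $c$. The graphs have quadratic area growth, so the last term integrates to at most $C/\log R$.

Now $\diverg\Xi$ is the measure with density $(p_i-p_j)\cdot\nu_{ij}$ on $G_i\cap G_j$. In $\Bbf_\rho$ it agrees with the measure $\mu_c$ which has density $|p_i-p_j|$ on $\Omega_i^c\cap\Omega_j^c$. Since $\Xi=Dh$ outside $\Bbf_{R^2}$, the divergence theorem gives
\[
\diverg\Xi\,(\Bbf_{2R^2})=\diverg Dh\,(\Bbf_{2R^2})=\|\Cbf\|(\Bbf_{2R^2})\,.
\]
Combining this with the claim, Proposition \ref{p:polytope}(b) and \eqref{e:tilt}, we obtain
\[
\|S\|(\Bbf_{2R^2}\setminus\Bbf_\rho)\leq\|\Cbf\|(\Bbf_{2R^2})-\mu_c(\Bbf_\rho)+\frac C{\log R}\,.
\]
Let $W$ be a boundary mod$(q)$ with compact support in $\Bbf_\rho$. Then $S+W$ is a competitor for $\Cbf$ in $\Bbf_{2R^2}$. Using the minimality of $\Cbf$ and letting $R\to\infty$, we find
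\[
\mu_c(\Bbf_\rho)\leq\|T_c+W\|(\Bbf_\rho)\,.
\]
Since all walls are good, $\|T_c\|\leq\mu_c$. Thus $T_c$ is minimizing. The choice $W=0$ shows in addition that $|u_i-u_j|_q=|p_i-p_j|$ for every wall.

Near $x_0$, the partition $\{\Omega_j^c\}$ agrees with the normal fan of $P'$ translated to $x_0$, and $P'$ is three-dimensional. The tangent cone to $T_c$ at $x_0$ is therefore a vertex cone, and its polytope is $P'$.
\end{proof}

We record two ways of finding a function $c$ to which the proposition applies.

\begin{lemma}\label{l:star}
In a minimizing polytope, every vertex of degree $4$ lies on a face which is not a triangle. In particular, not all faces are triangles.
\end{lemma}

\begin{proof}
Suppose that $v$ has degree $4$ and lies only on triangles. Let $c_v=-1$ and $c_i=0$ for $i\neq v$. Then $c\in\Lcal$.

Suppose that $i\in I_c(x)$ and $p_v\cdot x>p_i\cdot x$. A vertex which does not maximize a linear function has a neighbor with a larger value. Here $v$ is the only vertex with a larger value than $i$, so $i$ is a neighbor of $v$.

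Now let $I_c(x)=\{i,j\}$. If $v\in\{i,j\}$, the preceding observation shows that $ij$ is an edge. If $v\notin\{i,j\}$ and $p_v\cdot x\leq p_i\cdot x$, then $x$ exposes the segment $ij$ or the triangle $vij$, and again $ij$ is an edge. In the remaining case $i$ and $j$ are both neighbors of $v$, so they are adjacent or opposite. By Lemma \ref{l:good}(i), all walls are good.

Apply Proposition \ref{p:displace} at a vertex of $\Omega_v^c$. The vertices of $P'$ are $v$ and some of its neighbors, so there are at most five. This contradicts \eqref{e:euler}. For the last assertion, every convex polytope has a vertex of degree at most $5$, and our degrees are even.
\end{proof}

\begin{lemma}\label{l:two}
Suppose that at most two bad pairs occur as walls of elements of $\Lcal$. Then there is a non-affine $c\in\Lcal$ all of whose walls are good.
\end{lemma}

\begin{proof}
For a bad pair $ij$, let $K_{ij}$ be the set of $c\in\Lcal$ having $ij$ as a wall. It is a convex cone, as one sees by adding or scaling the corresponding points $x$. It is open, since a small change in $c$ can be compensated by moving $x$ along $p_i-p_j$. It contains no affine function, since the walls of an affine function are the edges of $P$. Hence some linear functional on $\Lcal$ vanishes on the affine functions and is positive on $K_{ij}$.

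Let $\lambda_1,\lambda_2$ be these functionals for the two pairs, taking zero for any that is missing. By \eqref{e:dim}, there is a non-affine $c$ with $\lambda_1(c)=0$. Replacing $c$ by $-c$ if necessary, we have $\lambda_2(c)\leq0$.
\end{proof}

\subsection{Proof of Theorem \ref{t:fourteen}}
Suppose that there are minimizing polytopes with $k\leq6$, and let $P$ be one with the least number of vertices. By \eqref{e:euler}, $\nV\leq10$.

It suffices to verify the hypothesis of Lemma \ref{l:two}. Indeed, Proposition \ref{p:displace} then gives a minimizing polytope with $\nV'<\nV$ vertices. Its faces are not all triangles, so it has at most $2\nV'-5\leq13$ faces. This contradicts the choice of $P$.

Let $d_f$ be the number of sides of the face $f$. Summing over either class of faces gives
\[
\sum_f(d_f-3)=\nE-3k=\nV-k-2\,.
\]
This is positive by Lemma \ref{l:star}. Thus $k+3\leq\nV\leq2k-2$, and $(k,\nV)$ is $(5,8)$, $(6,9)$ or $(6,10)$.

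\emph{The case $(6,9)$.} There are two quadrilaterals $f,f'$, and all other faces are triangles. Since $\nE=19$, eight vertices have degree $4$ and one vertex $z$ has degree $6$. By Lemma \ref{l:star}, $f$ and $f'$ are disjoint and contain all vertices except $z$. Eight edges leave each of them, so $z$ has equally many neighbors in $f$ and in $f'$, namely three. On the other hand, consider the four triangles which share an edge with $f$. The two outside neighbors of a vertex of $f$ are the apexes of the two such triangles containing it. The neighbors of $z$ in $f$ therefore split into disjoint pairs, which is a contradiction.

\emph{The cases $(5,8)$ and $(6,10)$.} Here all degrees equal $4$. By (F4), the graph of $P$ is that of the square antiprism, the pentagonal antiprism, the elongated square bipyramid, or the following graph $\mathsf G$. It consists of a hexagon $x_1\dots x_6$, an edge $aa'$ drawn inside it, an edge $bb'$ drawn outside it, and the edges joining
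\[
a\text{ to }x_5,x_6,x_1\,,\qquad a'\text{ to }x_2,x_3,x_4\,,\qquad b\text{ to }x_1,x_2,x_3\,,\qquad b'\text{ to }x_4,x_5,x_6\,.
\]
The elongated square bipyramid is excluded by Lemma \ref{l:star}. In an antiprism, two vertices on different bases form a good pair by Lemma \ref{l:good}(ii), so no bad pair is a wall.

It remains to consider $\mathsf G$. The pairs $x_{i-1}x_{i+1}$ and $ab$, $a'b$, $a'b'$, $ab'$ are opposite neighbors of vertices of the hexagon. The pairs $ax_3$, $a'x_6$, $bx_5$, $b'x_2$ are opposite neighbors of $a'$, $a$, $b'$, $b$ respectively. All these are good. The only other pairs which do not lie on a common face are $x_1x_4$, $x_2x_5$ and $x_3x_6$.

Every element of $\Lcal$ agrees with a single affine function on the two adjacent faces $ax_1x_2a'$ and $a'x_4x_5a$. So if $x_1x_4$ is a wall of some element of $\Lcal$, it is an edge of the convex hull of these two faces. The same holds for $x_2x_5$. The rest of the boundary of this convex hull is a disk bounded by the cycle $a,x_1,x_2,a',x_4,x_5$. The two pairs interlace on this cycle, so they cannot both be edges. Hence at most two bad pairs occur as walls. \qed

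\section{Choice of competitor and bounds on the density}\label{s:density}

For a three-dimensional convex polytope $P$, we write $A$ for its surface area and set
\[
L=\sum_ew_e\ell_e\,.
\]
If $P$ is minimizing, then $\|\Cbf\|(\Bbf_1)=L/2$. If moreover $q=5$, then every $w_e$ is $1$ or $2$. We then let $\nE_1$ be the number of edges with $w_e=1$, and $L_1$ the sum of $\ell_e$ over these edges. Since $\sum_ew_e=5k$, we have
\begin{equation}\label{e:light}
\nE_1=2\nE-5k\leq3k-8\,,\qquad \sum_e\ell_e=\frac{L+L_1}2\,.
\end{equation}
After bisecting the edges of length $2$, each face becomes a convex pentagon with unit sides, some of whose angles may be straight.

\subsection{Density bounds and proof of main results}
The proof of Theorem \ref{t:main} rests on the next three statements.

\begin{lemma}\label{l:pentagon}
A convex pentagon with unit sides and exterior angles $\epsilon_s\in[0,\pi)$, $s\in\Z_5$, has area at least $\sqrt{15}/4$, and satisfies
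\[
\sum_s(\epsilon_s+\epsilon_{s+1}-\pi)_+\leq2\arcsin\tfrac14\,.
\]
\end{lemma}

\begin{proposition}\label{p:upper}
Set $\beta(\psi)=\sin\psi-\psi\cos\psi$ and $\gamma(\psi)=\cos\psi\,(-\log\cos\psi-\psi^2/2)$. If $P$ is minimizing and $q=5$, then for all $\psi_1,\psi_2\in[0,\pi/2)$,
\begin{equation}\label{e:upper}
\frac54L\leq4\pi\cos\psi_1+8\pi\cos\psi_2+\beta(\psi_1)\frac{L+L_1}2+\beta(\psi_2)L+k\,\gamma(\psi_2)\arcsin\tfrac14\,.
\end{equation}
\end{proposition}

\begin{proposition}\label{p:lower}
Let $b\in[0,1]$ and $\Lambda(t)=\sqrt{t^2-b^2\sin^2t}$. Then $\Lambda$ is convex on $[0,\pi/2]$, and every three-dimensional convex polytope satisfies
\begin{equation}\label{e:lower}
\frac{3L^2}{8\pi}\geq(4+2b)A+\sum_ew_e^2\,\Lambda(\ell_e/2)\,.
\end{equation}
\end{proposition}

For $b=1$, dropping the last sum in \eqref{e:lower} leaves Minkowski's inequality $L^2\geq16\pi A$. We first show how the three statements imply the main results.

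\begin{proof}[Proof of Theorem \ref{t:main}]
Suppose that $P$ is a minimizing polytope for $q=5$. By Theorem \ref{t:fourteen}, $k\geq7$.

Taking $\psi_1=\psi_2=0$ in \eqref{e:upper} gives $L\leq48\pi/5<30.2$. Next take $\psi_1=0.5$ and $\psi_2=0.93$. Then
\begin{gather*}
4\pi\cos\psi_1+8\pi\cos\psi_2=26.05323\ldots\,,\qquad \gamma(\psi_2)\arcsin\tfrac14=0.01238\ldots\,,\\
\beta(\psi_1)=0.04063\ldots\,,\qquad\beta(\psi_2)=0.24563\ldots\,,
\end{gather*}
and \eqref{e:upper} yields
\begin{equation}\label{e:num1}
0.984\,L\leq26.0533+0.02032\,L_1+0.0124\,k\,.
\end{equation}

Now take $b=0.95$ in Proposition \ref{p:lower}. We have $\Lambda(7/8)=0.48367\ldots$ and $\Lambda'(7/8)=0.89104\ldots$. The tangent lines to $\Lambda$ at $7/8$ and at $0$ give
\[
\Lambda(\ell/2)\geq0.4455\,\ell-0.296\,,\qquad 4\Lambda(\ell/2)\geq 2\ell\sqrt{1-b^2}\geq0.3122\cdot2\ell\,.
\]
We use the first bound when $w_e=1$ and the second when $w_e=2$, and obtain
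\[
\sum_ew_e^2\,\Lambda(\ell_e/2)\geq0.3122\,L+0.1333\,L_1-0.296\,\nE_1\,.
\]
By Lemma \ref{l:pentagon}, $A\geq k\sqrt{15}/2$, so $5.9A\geq11.425\,k$. Together with \eqref{e:light}, the inequality \eqref{e:lower} now gives
\begin{equation}\label{e:num2}
\frac{3L^2}{8\pi}\geq10.537\,k+2.368+0.3122\,L+0.1333\,L_1\,.
\end{equation}
In particular $3L^2/(8\pi)-0.3122L>76$, which forces $L>26.5$.

Multiply \eqref{e:num1} by $6.56$ and use the result to eliminate $L_1$ from \eqref{e:num2}. This is allowed because $6.56\cdot0.02032<0.1333$. We find
\[
\frac{3L^2}{8\pi}\geq6.767\,L+10.455\,k-168.542\geq6.767\,L-95.36\,.
\]
However, the convex function $3L^2/(8\pi)-6.767L+95.36$ is less than $-0.13$ at both $L=26.5$ and $L=30.2$, so it is negative between them. This contradiction shows that there are no vertex cones mod$(5)$.

Now let $T$ be as in Assumption \ref{a:main} with $q=5$. Suppose that some tangent cone at a point $x$ is invariant along an $(m-2)$-dimensional subspace. By (F2) and what we have just proved, this cone is an open book or a hyperplane of multiplicity at most $2$. By (F3), $x\notin\Scal$. Hence $\Scal$ is empty if $m=2$. For $m\geq3$ it lies in the $(m-3)$-th stratum of the stationary varifold associated with $T$, which is countably $(m-3)$-rectifiable by \cite{NV}. It is relatively closed by definition.
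\end{proof}

\begin{proof}[Proof of Corollary \ref{c:bernstein}]
Project the part of the current in $\Bbf_R$ onto $\partial\Bbf_R$ from an interior point off its support, and reduce the multiplicities mod$(5)$. This gives a competitor of mass at most $8\pi R^2$. So there is a tangent cone at infinity, and by Theorem \ref{t:main} its density is at most $5/2$. Any singular point is classical and has density $5/2$. If there is one, the monotonicity formula shows that the current is a cone about it, and hence an open book. Otherwise each component of the support is a complete two-sided stable minimal surface, and hence a plane \cite{FCS}. These planes are disjoint, and finite in number by the mass bound.
\end{proof}

It remains to prove the three statements. The area bound in the lemma is a special case of the problem studied in \cite{BKM}; we include the short argument.

\begin{proof}[Proof of Lemma \ref{l:pentagon}]
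Our pentagons cannot degenerate to a segment, since its length would be both an integer and $5/2$. So there is one of least area. Suppose that it has four vertices with non-straight angles. Flex the quadrilateral which they span, keeping its side lengths fixed and moving the fifth vertex rigidly with the side it faces. Small flexes preserve convexity, and the sum $\vartheta\in(0,2\pi)$ of two opposite angles of the quadrilateral varies strictly monotonically. By Bretschneider's formula, the squared area of the quadrilateral is $c_1-c_2\cos^2(\vartheta/2)$ with $c_2>0$. This has no local minimum. Hence the pentagon of least area is the triangle with sides $2,2,1$, whose area is $\sqrt{15}/4$.

Denote the vertices by $y_s$, and suppose that $\epsilon_1+\epsilon_2=\pi+2\phi$ with $\phi>0$. The directions of the four sides other than $y_1y_2$ lie in an arc of length $\pi-2\phi$. Their sum is a unit vector, so $4\sin\phi\leq1$.

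It remains to see that at most one term of the sum is positive. Since $\sum_s\epsilon_s=2\pi$, two positive terms would have to be consecutive, say $s=1$ and $s=2$. Expanding the square of the sum of three consecutive sides gives
\[
|y_3-y_0|^2=1+8\cos\frac{\epsilon_1}2\cos\frac{\epsilon_2}2\cos\frac{\epsilon_1+\epsilon_2}2<1\,.
\]
Likewise $|y_4-y_1|<1$. But these two diagonals intersect, so the sum of their lengths is at least $|y_1-y_0|+|y_4-y_3|=2$, a contradiction.
\end{proof}

\subsection{Construction of competitor}

\begin{proof}[Proof of Proposition \ref{p:upper}]
By continuity we may assume $\psi_1,\psi_2>0$. For $s\in\Z_5$, let $D^1_s\subset\Sph$ be the interior of the union of the cells with label $s$. Define $D^2_s$ in the same way, using the cells with label $s$ or $s+1$.

The five vertices of the pentagon associated with a face $f$ correspond, in cyclic order, to the five labels. Near $n_f$, the set $D^1_s$ is therefore empty or a sector of angle $\epsilon_s<\pi$, and $D^2_s$ is a sector of angle $\epsilon_s+\epsilon_{s+1}$. For each of these sets $D$, let $\mathcal R(D)$ be the sum of $(\theta-\pi)_+$ over its corner angles $\theta$.

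Every arc $e^*$ bounds two of the sets $D^1_s$ and $2w_e$ of the sets $D^2_s$. By \eqref{e:light} and Lemma \ref{l:pentagon},
\begin{equation}\label{e:sums}
\begin{aligned}
\sum_s\Hcal^2(D_s^1)&=4\pi\,,&\quad\sum_s\Hcal^1(\partial D^1_s)&=L+L_1\,,&\quad\sum_s\mathcal R(D^1_s)&=0\,,\\
\sum_s\Hcal^2(D_s^2)&=8\pi\,,&\quad\sum_s\Hcal^1(\partial D^2_s)&=2L\,,&\quad\sum_s\mathcal R(D^2_s)&\leq4k\arcsin\tfrac14\,.
\end{aligned}
\end{equation}

Fix $D=D^j_s$ and $\psi=\psi_j$. For $\omega\in D$, set
\[
\zeta(\omega)=\big(\psi-2\dist_{\Sph}(\omega,\partial D)\big)_+\,,\qquad\sigma(\omega)=\frac{\cos\psi}{\cos\zeta(\omega)}\,.
\]
Then $\sigma<1$ in $D$ and $\sigma=1$ on $\partial D$. Hence the set
\[
\widehat D=\{r\omega:\omega\in D,\ r>\sqrt{\sigma(\omega)}\}
\]
agrees with the cone over $D$ outside $\Bbf_1$, and its boundary in $\Bbf_1$ is the radial graph $r=\sqrt\sigma$ over $D$. The area of this graph is
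\[
\Phi(D)=\int_D\sqrt{\sigma^2+\tfrac14|\nabla\sigma|^2}=\cos\psi\int_D(1+\tan^2\zeta)\,.
\]
A point of $\partial D$ nearest to a given point of $D$ is either interior to an arc or a corner of angle at least $\pi$. At distance $t$, Fermi coordinates along the arcs have Jacobian $\cos t\leq1$, and polar coordinates at the corners have Jacobian $\sin t\leq t$. Therefore
\[
\int_D\tan^2\zeta\leq\int_0^{\psi/2}\tan^2(\psi-2t)\,\big(\Hcal^1(\partial D)+t\,\mathcal R(D)\big)\,dt\,.
\]
Evaluating the integral, we obtain
\begin{equation}\label{e:Phi}
\Phi(D)\leq\Hcal^2(D)\cos\psi+\tfrac12\beta(\psi)\,\Hcal^1(\partial D)+\tfrac14\gamma(\psi)\,\mathcal R(D)\,.
\end{equation}

For $s\in\Z_5$, consider the cycle
\[
S_s=\partial\Big(\llbracket\widehat D^2_{s+1}\rrbracket+\llbracket\widehat D^1_{s+2}\rrbracket-\llbracket\widehat D^2_{s-2}\rrbracket-\llbracket\widehat D^1_{s-2}\rrbracket\Big)\,.
\]
On $\Omega_i\setminus\Bbf_1$, the multiplicity of the chain in parentheses is the representative of $u_i-s$ in $\{-2,\dots,2\}$. So $S_s-\Cbf$ is, mod$(5)$, the boundary of a chain supported in $\overline\Bbf_1$. Neither $S_s$ nor $\Cbf$ has mass on $\Sph$. By minimality,
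\[
\frac L2\leq\Phi(D^2_{s+1})+\Phi(D^1_{s+2})+\Phi(D^2_{s-2})+\Phi(D^1_{s-2})\,.
\]
Summing over $s$ gives $\frac54L\leq\sum_s\big(\Phi(D^1_s)+\Phi(D^2_s)\big)$. Now \eqref{e:upper} follows from \eqref{e:sums} and \eqref{e:Phi}.
\end{proof}

\subsection{A refinement of Minkowski's inequality}
We follow the classical proof by spherical harmonics (see \cite{Groemer}), and then bound its remainder edge by edge.

\begin{proof}[Proof of Proposition \ref{p:lower}]
The function $y=\Lambda^2$ satisfies $y(0)=y'(0)=0$, and $y''=2-2b^2\cos2t$ is non-negative and non-decreasing on $[0,\pi/2]$. Thus $(y')^2=2\int_0^t y'y''\leq2yy''$, which is the convexity of $\Lambda$.

From now on $h$ is regarded as a function on $\Sph$, and unmarked integrals are over $\Sph$. Translate $P$ so that $h$ is orthogonal to the linear functions. In each cell we have $\Delta h=-2h$, and the normal derivative of $h$ jumps by $w_e$ across $e^*$. Integrating by parts,
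\begin{equation}\label{e:ibp}
2\int h=L\,,\qquad\int\big(2h^2-|\nabla h|^2\big)=\sum_ew_e\int_{e^*}h=2A\,.
\end{equation}
To see the last equality, let $e=ij$ lie on the faces $f$ and $g$. Then $\int_{e^*}h=p_i\cdot(\tau_{f,e}+\tau_{g,e})$, where $\tau_{f,e}$ is the outer unit conormal of $f$ along $e$. For each face $f$, the sum of $w_e\,p_i\cdot\tau_{f,e}$ over its edges is twice its area.

Set $\mathcal G=\int|\nabla h|^2$, so that $\int h^2=A+\mathcal G/2$. Let $\bar h=L/(8\pi)$ be the mean of $h$. Since $h-\bar h$ contains only harmonics of degree at least $2$, we have $\int(h-\bar h)^2\leq\mathcal G/6$. Hence
\begin{equation}\label{e:wirt}
\frac{L^2}{16\pi}=\int h^2-\int(h-\bar h)^2\geq A+\frac{\mathcal G}3\,.
\end{equation}

We now bound $\mathcal G$ from below. The function $r=(h^2+|\nabla h|^2)^{1/2}$ equals the constant $|p_i|$ on the $i$-th cell, and
\begin{equation}\label{e:amgm}
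2\int rh\leq\int(r^2+h^2)=2A+2\mathcal G\,.
\end{equation}
For an edge $e=ij$, the vector $\nu_e=(p_i-p_j)/w_e$ is the inner conormal of the $i$-th cell along $e^*$. Integrating $2h=-\Delta h$ over each cell gives
\[
2\int rh=\sum_{e=ij}\ell_e\,\big(|p_i|\,p_i-|p_j|\,p_j\big)\cdot\nu_e\,.
\]
Let $\rho_e$ be the distance from the origin to the line containing $e$. The coefficient of $\ell_e$ above is the increment of $t\mapsto t\sqrt{\rho_e^2+t^2}$ over an interval of length $w_e$. The derivative of this function is even and increasing in $|t|$, so the increment is least when the interval is centered at $0$. Therefore
\begin{equation}\label{e:edge}
2\int rh\geq\sum_ew_e\ell_e\sqrt{\rho_e^2+w_e^2/4}\,.
\end{equation}

Along $e^*$ we have $h=\rho_e\cos(t-t_0)$ in terms of the arc length $t$. So $\int_{e^*}h\leq2\rho_e\sin(\ell_e/2)$. The vector $\big(2b\sin(\ell_e/2),\,2\Lambda(\ell_e/2)\big)$ has length $\ell_e$, and the Cauchy--Schwarz inequality gives
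\[
\ell_e\sqrt{\rho_e^2+w_e^2/4}\geq2b\rho_e\sin(\ell_e/2)+w_e\Lambda(\ell_e/2)\geq b\int_{e^*}h+w_e\Lambda(\ell_e/2)\,.
\]
Inserting this into \eqref{e:edge} and using \eqref{e:ibp} and \eqref{e:amgm}, we find
\[
2A+2\mathcal G\geq2bA+\sum_ew_e^2\,\Lambda(\ell_e/2)\,.
\]
By \eqref{e:wirt}, $3L^2/(8\pi)\geq6A+2\mathcal G$, and \eqref{e:lower} follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AA} W.~K. Allard and F.~J. Almgren, \emph{The structure of stationary one dimensional varifolds with positive density}, Invent. Math. \textbf{34} (1976), 83--97.

\bibitem{BKM} K.~B\"or\"oczky, G.~Kert\'esz and E.~Makai, Jr., \emph{The minimum area of a simple polygon with given side lengths}, Period. Math. Hungar. \textbf{39} (1999), 33--49.

\bibitem{Brakke} K.~A. Brakke, \emph{Minimal cones on hypercubes}, J. Geom. Anal. \textbf{1} (1991), 329--338.

\bibitem{BDG} H.~J. Broersma, A.~J.~W. Duijvestijn and F.~G\"obel, \emph{Generating all 3-connected 4-regular planar graphs from the octahedron graph}, J. Graph Theory \textbf{17} (1993), 613--620.

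\bibitem{Conway} J.~H. Conway, \emph{An enumeration of knots and links, and some of their algebraic properties}, Computational Problems in Abstract Algebra, Pergamon, Oxford, 1970, 329--358.

\bibitem{DLHMSS} C.~De Lellis, J.~Hirsch, A.~Marchese, L.~Spolaor and S.~Stuvard, \emph{Area minimizing hypersurfaces modulo $p$: a geometric free-boundary problem}, J. Funct. Anal. \textbf{290} (2026), 111442.

\bibitem{DLHMSS-fine} C.~De Lellis, J.~Hirsch, A.~Marchese, L.~Spolaor and S.~Stuvard, \emph{Fine structure of the singular set of area minimizing hypersurfaces modulo $p$}, arXiv:2201.10204.

\bibitem{DLHMS} C.~De Lellis, J.~Hirsch, A.~Marchese and S.~Stuvard, \emph{Regularity of area minimizing currents mod $p$}, Geom. Funct. Anal. \textbf{30} (2020), 1224--1336.

\bibitem{Federer} H.~Federer, \emph{The singular sets of area minimizing rectifiable currents with codimension one and of area minimizing flat chains modulo two with arbitrary codimension}, Bull. Amer. Math. Soc. \textbf{76} (1970), 767--771.

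\bibitem{FCS} D.~Fischer-Colbrie and R.~Schoen, \emph{The structure of complete stable minimal surfaces in 3-manifolds of non-negative scalar curvature}, Comm. Pure Appl. Math. \textbf{33} (1980), 199--211.

\bibitem{Groemer} H.~Groemer, \emph{Geometric Applications of Fourier Series and Spherical Harmonics}, Cambridge University Press, 1996.

\bibitem{LM} G.~Lawlor and F.~Morgan, \emph{Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms}, Pacific J. Math. \textbf{166} (1994), 55--83.

\bibitem{MS} P.~Minter and S.~Stanbury, \emph{Area minimising hypersurfaces mod $p$ do not admit immersed branch points}, arXiv:2603.03100.

\bibitem{MW} P.~Minter and N.~Wickramasekera, \emph{A structure theory for stable codimension 1 integral varifolds with applications to area minimising hypersurfaces mod $p$}, J. Amer. Math. Soc. \textbf{37} (2024), 861--927.

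\bibitem{Morgan} F.~Morgan, \emph{Regularity of area-minimizing surfaces in 3D polytopes and of invariant hypersurfaces in $\R^n$}, arXiv:math/0404481.

\bibitem{NV} A.~Naber and D.~Valtorta, \emph{The singular structure and regularity of stationary varifolds}, J. Eur. Math. Soc. \textbf{22} (2020), 3305--3382.

\bibitem{Polya} G.~P\'olya, \emph{Two more inequalities between physical and geometrical quantities}, J. Indian Math. Soc. \textbf{24} (1960), 413--419.

\bibitem{SSS} A.~Skorobogatova, L.~Spolaor and S.~Stuvard, \emph{Structure of two-dimensional mod$(q)$ area-minimizing currents near flat singularities: the codimension one case}, arXiv:2506.17813.

\bibitem{Taylor} J.~E. Taylor, \emph{Regularity of the singular sets of two-dimensional area-minimizing flat chains modulo $3$ in $\R^3$}, Invent. Math. \textbf{22} (1973), 119--159.

\bibitem{White79} B.~White, \emph{The structure of minimizing hypersurfaces mod $4$}, Invent. Math. \textbf{53} (1979), 45--58.

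\bibitem{White86} B.~White, \emph{A regularity theorem for minimizing hypersurfaces modulo $p$}, Proc. Sympos. Pure Math. \textbf{44}, Amer. Math. Soc., 1986, 413--427.

\end{thebibliography}

\end{document}
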